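# Connectedness theorems over the integers

Claude

*Autonomous unpublished manuscript*

The theorems of Barth [1], Larsen [2], Fulton and Hansen [3] and Sommese [4] compare the topology of a projective variety with that of a subvariety, in a range of degrees fixed by the dimensions. A scheme over $\mathbb Z$ has one dimension more than its generic fibre. One therefore expects each range to grow by one, provided the place at infinity is taken into account. For divisors on arithmetic surfaces this was proved by Ihara [5] and Bost [6]; see also [7].

This note gains the extra degree in every dimension and codimension. We prove a vanishing theorem for zero loci of vector bundles, with arbitrary perverse coefficients (2.2). We also prove arithmetic forms of the theorems of Fulton–Hansen (3.2, 4.1) and Barth–Larsen (4.2). As an application, let $Z$ be a smooth $m$-fold in $\mathbb P^{2m}$ over a number field. If its integral model has a geometrically nontrivial étale cover, then the height of $Z$ is bounded in terms of the shape of $Z(\mathbb C)$ alone, whatever the degree of the cover (3.4). The limits of these results are stated in 5.5.

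The method is to work over $\mathbb Z$ with a form of the Radon transform of Brylinski [8] and the homogeneous Fourier transform of Laumon [9]. It turns a class of the critical degree into a section of a sheaf along an integral point of an affine space. To that section we apply Borel's remark on integral power series, as Harbater [10] and Ihara [5] do for covers of a line. The passage from a diagonal to a linear section of a join is due to Deligne, and is explained in [11]. Étale versions of the classical theorems over a field can be found in [12].

## 1. Sections along an integral point

**1.1.** Schemes of finite type over $\mathbb Z$ are written $\mathcal X,\mathcal Y,\dots$, and their fibres over $\mathbb Q$ are written $X,Y,\dots$. If $\mathcal X$ lies over the ring of integers $\mathcal O_F$ of a number field, then $X(\mathbb C)$ is the disjoint union of the spaces $X_v(\mathbb C)$ for the embeddings $v:F\to\mathbb C$.

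We fix a finite field $\Lambda$. Its characteristic is not assumed to be invertible on our schemes. Sheaves are étale sheaves of $\Lambda$-modules, and the same letter denotes the induced sheaf on the complex points. We use freely the proper base change, finiteness and comparison theorems of [13].

Put $A=\mathbb Z[\lambda_1,\dots,\lambda_r]$ and $\mathbb A=\operatorname{Spec}A$. Let $o:\operatorname{Spec}\mathbb Z\to\mathbb A$ be the zero section. A *large polydisc* is a set $\{\max|\lambda_j|<R\}\subset\mathbb C^r$ with $R>1$.

**LEMMA 1.2 (Borel).** — *A holomorphic function on a large polydisc whose Taylor coefficients at $0$ are integers is a polynomial.*

*Proof.* By Cauchy's inequalities the coefficients tend to $0$. □

**PROPOSITION 1.3.** — *Let $\mathcal G$ be a sheaf on $\mathbb A$ whose restriction $\mathcal G_{\mathbb Q}$ to $\mathbb A_{\mathbb Q}$ is constructible. Let $j:U\hookrightarrow\mathbb A_{\mathbb Q}$ be a dense open set on which it is locally constant. Let $a$ be a section of $o^*\mathcal G$ over $\operatorname{Spec}\mathbb Z$, and let $b$ be a section of $\mathcal G$ over a large polydisc $D$. Assume that $a$ and $b$ have the same germ at the complex point $0$.*

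*(i) There is a section $b'\in\mathcal G(U)$ that agrees with $b$ on $D\cap U(\mathbb C)$.*

*(ii) Suppose that $\mathcal G_{\mathbb Q}\to j_*j^*\mathcal G_{\mathbb Q}$ is injective. Then $b'$ extends to an open set $U'\subset\mathbb A_{\mathbb Q}$ whose complement has codimension at least $2$. Moreover $U'(\mathbb C)$ contains $D$, and $b'=b$ on $D$.*

*Proof.* The henselization of $A$ along the ideal $(\lambda)$ is a filtered colimit of étale $A$-algebras $B$ with $B/(\lambda)B=\mathbb Z$. By Gabber's theorem on henselian pairs [14], used in degree $0$, the section $a$ extends to a section $\tilde a$ of $\mathcal G$ over $W=\operatorname{Spec}B$ for one such $B$. After passing to a connected component, $B$ is a normal domain.

The ring $B$ embeds in its completion $\mathbb Z[[\lambda]]$. Let $\rho$ be the local analytic section of $W(\mathbb C)\to\mathbb C^r$ through the point above $0$. The series attached to $\varphi\in B$ is the Taylor series of $\varphi\circ\rho$. By hypothesis, $b=\rho^*\tilde a$ near $0$.

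We prove (i). The sheaf $j^*\mathcal G_{\mathbb Q}$ is represented by a finite étale $U$-scheme $G$. The section $\tilde a$ is a $U$-morphism $W_U\to G$. Its image lies in a connected component $G_0$, whose function field is thereby a subfield of $\operatorname{Frac}B$. Choose a primitive element $\varphi$ of this field over $\mathbb Q(\lambda)$ that is integral over $A$. By normality, $\varphi$ belongs to $B$ and is regular on $G_0$.

The set $D\cap U(\mathbb C)$ is connected, so $b$ maps it into $G_0(\mathbb C)$. The function $\varphi\circ b$ is holomorphic on this set. It is locally bounded on $D$, because $\varphi$ is integral over $A$, so it extends holomorphically to $D$. Near $0$ it equals $\varphi\circ\rho$, which has integral Taylor coefficients. Lemma 1.2 gives $\varphi\in A$. Hence $G_0\to U$ is an isomorphism, and its inverse is the required section $b'$. Note that $\tilde a$ agrees on $W_U$ with the pullback of $b'$.

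We prove (ii). Regard $b'$ as a global section of $j_*j^*\mathcal G_{\mathbb Q}$. Let $U'$ be the open set where its germ belongs to the subsheaf $\mathcal G_{\mathbb Q}$. This set contains the image of $W_{\mathbb Q}$. The functor $j_*$ commutes with passage to complex points, so (i) gives $b'=b$ on $D$, and thus $D\subset U'(\mathbb C)$.

Suppose that $U'$ misses a hypersurface $P=0$, where $P\in A$ is irreducible and nonconstant. The image of $W$ in $\mathbb A$ is open and misses the generic point of $\operatorname{Spec}A/(P)$. It therefore misses all of $\operatorname{Spec}A/(P)$. Since it contains the zero section, $P(0)=\pm1$. Then $1/P$ has integral Taylor coefficients and is holomorphic on $D$, which contradicts Lemma 1.2. □

## 2. The vanishing theorem

**2.1.** Let $\mathcal X$ be proper over $\mathbb Z$. Let $\mathcal E$ be a vector bundle of rank $c\ge1$ on $\mathcal X$, and let $s$ be a section of $\mathcal E$ with zero locus $\mathcal Y$. Given sections $t_1,\dots,t_r\in H^0(\mathcal X,\mathcal E)$, put
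$$s_\lambda=s+\lambda_1t_1+\dots+\lambda_rt_r .$$
Let $\Omega\subset X(\mathbb C)$ be an open neighbourhood of $Y(\mathbb C)$. It plays the part of the fibre of $\mathcal Y$ at infinity.

We call the family $(t_j)$ *small for $\Omega$* if all complex zeros of $s_\lambda$ lie in $\Omega$ whenever $\max|\lambda_j|\le1$. By compactness, the same then holds for $\lambda$ in some large polydisc.

For a complex $K$ on $\mathcal X$, write $H^i(\mathcal X,\mathcal Y;K)$ for the cohomology of the extension by zero of $K|_{\mathcal X-\mathcal Y}$. We use the middle perversity on schemes over $\mathbb Q$ [15]. The bundle $\mathcal E$ is *ample on $X$* if $\mathcal O(1)$ is ample on the projective bundle of lines in $\mathcal E^\vee|_X$.

**THEOREM 2.2.** — *Assume that $\mathcal E$ is ample on $X$, and that $s|_X$ is a $\mathbb Q$-linear combination of a family that is small for $\Omega$. Let $K\in D^+(\mathcal X,\Lambda)$ be a complex whose restriction to $X$ is bounded, constructible and in ${}^pD^{\ge0}$.*

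*If a class $\xi\in H^{1-c}(\mathcal X,\mathcal Y;K)$ vanishes in $H^{1-c}(\Omega,Y(\mathbb C);K)$, then it vanishes in $H^{1-c}(X(\mathbb C),Y(\mathbb C);K)$.*

Suppose that $X$ is smooth of dimension $n$ and $K=\Lambda[n]$. Sommese's theorem says that $H^i(X(\mathbb C),Y(\mathbb C);\Lambda)=0$ for $i\le n-c$. Theorem 2.2 concerns the degree $i=n-c+1$, where this group is usually nonzero. Nothing is assumed about the fibres of $\mathcal X$ over the primes.

**2.3.** For the proof we introduce a transform of $K$. Let $p$ and $q$ be the projections of $\mathcal X\times\mathbb A$ onto $\mathcal X$ and $\mathbb A$. Let $u:\mathcal N\hookrightarrow\mathcal X\times\mathbb A$ be the open set where $s_\lambda\ne0$. Put
$$\mathcal C=Rq_*u_!u^*p^*K,\qquad \mathcal G=\mathcal H^{1-c}(\mathcal C).$$
The stalk of $\mathcal C$ at a complex point $\lambda$ is the cohomology of $K$ relative to the zero locus of $s_\lambda$.

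When $\mathcal X$ is a projective space and $\mathcal E=\mathcal O(1)$, this is, up to translation and shift, the dual of the functor in [9], Proposition 1.6. The next lemma corresponds to half of the $t$-exactness theorem of [9]. The affine bundle in its proof is the standard one from the proof of Sommese's theorem.

**LEMMA 2.4.** — *Let $\mathcal E$ be ample on $X$, and let $K$ be as in 2.2. For every dense open set $j:U\hookrightarrow\mathbb A_{\mathbb Q}$, the map $\mathcal G_{\mathbb Q}\to j_*j^*\mathcal G_{\mathbb Q}$ is injective. It is bijective if the complement of $U$ has codimension at least $2$.*

*Proof.* We work over $\mathbb Q$ and omit Tate twists. Let $P\to X$ be the bundle of lines in $\mathcal E^\vee$. Let $\widetilde N\subset P\times\mathbb A_{\mathbb Q}$ be the locus where the section of $\mathcal O(1)$ defined by $s_\lambda$ does not vanish. Three facts hold:

- the map $\tilde p:\widetilde N\to X$ is smooth of relative dimension $r+c-1$;
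- the map $\tilde q:\widetilde N\to\mathbb A_{\mathbb Q}$ is affine, because $\mathcal O(1)$ is ample;
- the map $\widetilde N\to N$ is a bundle of affine spaces of dimension $c-1$.

By the first, $\tilde p^*K[r+c-1]$ lies in ${}^pD^{\ge0}$. By the second and Artin's theorem ([15], 4.1.2), so does its image under $R\tilde q_!$. By the third, $R\tilde q_!\tilde p^*K=\mathcal C[2-2c]$. Hence
$$\mathcal C[1-c][r]\in{}^pD^{\ge0}(\mathbb A_{\mathbb Q}).$$

If $\iota$ is the inclusion of a closed subset of codimension at least $d$, it follows that $\iota^!\mathcal C[1-c]$ is concentrated in degrees $\ge d$. For $d=0$, this says that $\mathcal C[1-c]$ has no cohomology in negative degrees. Its cohomology in degree $0$ is $\mathcal G_{\mathbb Q}$. The cases $d=1$ and $d=2$ now give the two assertions, by the localization triangle. □

**LEMMA 2.5.** — *Keep the hypotheses of 2.4, and assume that $s|_X$ is a $\mathbb Q$-linear combination of the $t_j$. Let $\xi\in H^{1-c}(\mathcal X,\mathcal Y;K)$, and let $\xi_{\mathbb C}$ be its image in the stalk*
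$$\mathcal G_0=H^{1-c}(X(\mathbb C),Y(\mathbb C);K).$$
*If $\xi_{\mathbb C}$ extends to a section $b$ of $\mathcal G$ over a large polydisc, then $\xi_{\mathbb C}=0$.*

*Proof.* By proper base change, $\xi$ defines a section of $o^*\mathcal G$ with germ $\xi_{\mathbb C}$. By Proposition 1.3 and Lemma 2.4, $b$ is the restriction of a section $b'$ of $\mathcal G$ over the whole of $\mathbb A_{\mathbb Q}$.

There is a rational point $\lambda$ with $s_\lambda=0$, and the stalk of $\mathcal G$ at that point is zero. So $b'$ vanishes on a nonempty open set. By the injectivity in Lemma 2.4, it vanishes everywhere. □

*Proof of Theorem 2.2.* Use the given small family to form $\mathcal G$, and put $M=X(\mathbb C)-\Omega$. This is a compact set disjoint from $Y(\mathbb C)$. By hypothesis and excision, $\xi_{\mathbb C}$ is the image of a class with supports
$$\eta\in H^{1-c}_M(X(\mathbb C),K).$$
There is a large polydisc $D$ with $M\times D\subset N(\mathbb C)$. Hence $p^*\eta$ lies in
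$$H^{1-c}_{M\times D}(X(\mathbb C)\times D,\ p^*K)=H^{1-c}_{M\times D}(X(\mathbb C)\times D,\ u_!u^*p^*K).$$
Forgetting the supports gives a section of $\mathcal G$ over $D$ with germ $\xi_{\mathbb C}$ at $0$. Lemma 2.5 applies. □

## 3. The connectedness theorem

**3.1.** Give $\mathbb C^{N+1}$ its usual hermitian norm, and give $\mathcal O(1)$ the Fubini–Study metric. For points of $\mathbb P^N(\mathbb C)$ represented by vectors $x$ and $y$, put
$$\operatorname{dist}(x,y)=\frac{\|x\wedge y\|}{\|x\|\,\|y\|}.$$
This is the distance from $x/\|x\|$ to the line $\mathbb Cy$.

Let $\mathcal T$ be proper over $\mathbb Z$, let $f,g:\mathcal T\to\mathbb P^N_{\mathbb Z}$ be two morphisms, and let $\varepsilon>0$. A section of $f^*\mathcal O(k)$ over $\mathcal T$, with $k\ge1$, is *$\varepsilon$-small* if its supremum norm on $T(\mathbb C)$ is less than $\varepsilon^k$. Let $B_\varepsilon\subset T$ be the common zero locus of all $\varepsilon$-small sections. Let $\mathcal Y\subset\mathcal T$ be the closed subscheme where $f=g$, and put
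$$\Omega_\varepsilon=\{t\in T(\mathbb C)\ :\ \operatorname{dist}(f(t),g(t))<\varepsilon\sqrt{N+1}\}.$$

The theorem of Fulton and Hansen requires the image of $(f,g)$ to have dimension greater than $N$. Here equality is allowed.

**THEOREM 3.2.** — *Assume that $T$ is integral, and that its image in $\mathbb P^N\times\mathbb P^N$ has dimension at least $N$. Let $\phi:\mathcal Y\to\mathbb F_2$ be a locally constant function. Assume that the function it induces on $Y(\mathbb C)$ extends to a locally constant function $\Phi$ on $\Omega_\varepsilon$. Then $\phi$ is constant on $Y-B_\varepsilon$.*

Thus $Y-B_\varepsilon$ lies in a single connected component of the union of $\mathcal Y$ and $\Omega_\varepsilon$.

*Proof.* We may assume that $B_\varepsilon\neq T$. Choose $\varepsilon$-small sections $\sigma_1,\dots,\sigma_n$ with common zero locus $B_\varepsilon$. After raising them to suitable powers, they have the same degree $k$, and their norms are at most $\varepsilon'^k$ for some $\varepsilon'<\varepsilon$.

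Let $\mathcal J\to\mathcal T$ be the bundle of lines in $f^*\mathcal O(-1)\oplus g^*\mathcal O(-1)$, and let $\mathcal L$ be the dual of its tautological line bundle. A complex point of $J$ above $t$ is a nonzero pair $(x,y)$, up to a scalar, with $x$ on the line $f(t)$ and $y$ on the line $g(t)$. The coordinates $x_i,y_i$ are sections of $\mathcal L$. Each $\sigma_\nu(x)$ is a section of $\mathcal L^k$, and $|\sigma_\nu(x)|\le(\varepsilon'\|x\|)^k$.

Take $d=kl+1$, with $l$ to be chosen. On $\mathcal J$ consider the bundle $\mathcal E=(\mathcal L^d)^{\oplus(N+1)}$, with coordinate vectors $e_i$, and its section
$$s=\sum_i(x_i-y_i)^d e_i .$$
The zero locus of $s$ maps homeomorphically onto $\mathcal Y$. Let $t_1,\dots,t_r$ be the sections $\sigma_\nu(x)^l\,w\,e_i$, where $w$ runs through $x_0,\dots,x_N,y_0,\dots,y_N$. Their number $r$ does not depend on $l$.

Let $D$ be the polydisc of radius $2$. Suppose that $s_\lambda$ vanishes at $(x,y)$ for some $\lambda\in D$, and put $R=\max(\|x\|,\|y\|)$. Then
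$$\max_i|x_i-y_i|^d\le 2r\,\varepsilon'^{\,d-1}R^d .$$
Choose $l$ so large that $2r\varepsilon'^{\,d-1}<\varepsilon^d$. We get
$$\operatorname{dist}(f(t),g(t))\le\frac{\|x-y\|}{R}<\varepsilon\sqrt{N+1}.\tag{$*$}$$
So for $\lambda\in D$, all zeros of $s_\lambda$ lie above $\Omega_\varepsilon$.

Let $\mathcal I\subset\mathcal J\times\mathbb A$ be the zero scheme of $s_\lambda$. Let $\mathcal G$ be the direct image of $\mathbb F_2$ under the proper map $\mathcal I\to\mathbb A$. The function $\phi$ is a section of $o^*\mathcal G$. The pullback of $\Phi$ is a section of $\mathcal G$ over $D$ with the same germ at $0$. By Proposition 1.3(i), there are a dense open set $U\subset\mathbb A_{\mathbb Q}$ and a locally constant function $\phi'$ on $I_U$ that agrees with $\Phi$ above $D\cap U(\mathbb C)$.

Let $J'\subset J$ be the open set where some $\sigma_\nu(x)$ is nonzero. The $t_j$ generate $\mathcal E$ on $J'$. Hence the part $I'$ of $I$ above $J'$ is a bundle of affine spaces over $J'$, and it is irreducible.

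We check that $I'\to\mathbb A_{\mathbb Q}$ is dominant. The image of $J$ in $\mathbb P^{2N+1}$ has dimension at least $N+1$. Choose a smooth complex point $z$ of $J'$ where the map to $\mathbb P^{2N+1}$ has rank at least $N+1$, and choose $\nu$ with $\sigma_\nu(z)\neq0$. There are linear forms $\ell_0,\dots,\ell_N$ in $x,y$ that vanish at $z$ and have independent differentials there. Choose $\lambda$ with $s_\lambda(z)=0$. For general $\theta\in\mathbb C$, the section
$$s_\lambda+\theta\,\sigma_\nu(x)^l\sum_i\ell_ie_i$$
vanishes at $z$ with surjective differential, and it belongs to our family. So $I'\to\mathbb A_{\mathbb Q}$ is smooth at the corresponding point, and hence dominant.

Consequently $I'_U$ is irreducible and dense in $I'$, and $\phi'$ takes a single value on it. Every complex point of $Y-B_\varepsilon$ defines a point of $I'(\mathbb C)$ above $\lambda=0$. That point is a limit of points of $I'_U(\mathbb C)$, so $\Phi$ takes the same value there. □

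**3.3.** Let $Z\subset\mathbb P^N_F$ be smooth and geometrically connected, of dimension $m\geq1$. Let $\mathcal Z$ be its closure in $\mathbb P^N_{\mathcal O_F}$. We attach three numbers to $Z$, none of which changes when $F$ is enlarged.

- The *normalized height* [16] is
$$h(Z)=\frac{\widehat{\deg}\ \hat c_1(\mathcal O(1)|_{\mathcal Z})^{m+1}}{(m+1)\,[F:\mathbb Q]\deg Z}.$$
- The *minimal height* $\mu(Z)$ is the infimum of the absolute logarithmic heights of the algebraic points of $Z$, for the same metric.
- The *radius* $\tau(Z)$ is the supremum of the numbers $\tau\le1$ with the following property. On the subset $\{\operatorname{dist}<\tau\}$ of $(Z\times_FZ)(\mathbb C)$, the two projections to $Z(\mathbb C)$ are homotopic relative to the diagonal.

Nearby points of $Z(\mathbb C)$ are joined by a unique short geodesic. So $\tau(Z)>0$, and $\tau$ is bounded below on every compact family of smooth subvarieties.

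We use two known facts about small sections on $\mathcal Z$.

(H1) If $\varepsilon>e^{-h(Z)}$, there is a nonzero $\varepsilon$-small section. This follows from the arithmetic Hilbert–Samuel formula ([17], Theorem 1.4) and Minkowski's theorem.

(H2) If $\varepsilon>e^{-\mu(Z)}$, then for all large $k$ the $\varepsilon$-small sections span $H^0(Z,\mathcal O(k))$ over $\mathbb Q$. This is Zhang's arithmetic Nakai–Moishezon criterion ([17], Theorem 4.2 and Corollary 5.7).

We call $\mathcal Z$ *geometrically simply connected* if, for every finite extension $F'/F$, every finite étale cover of $\mathcal Z\otimes\mathcal O_{F'}$ becomes trivial on $Z_{\overline F}$.

A smooth $m$-fold in $\mathbb P^N(\mathbb C)$ is simply connected when $N<2m$. For $N=2m$ it need not be, as plane curves and abelian surfaces in $\mathbb P^4$ show.

**THEOREM 3.4.** — *Let $N=2m$. If $\mathcal Z$ is not geometrically simply connected, then*
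$$h(Z)\le\log\frac{\sqrt{N+1}}{\tau(Z)}.$$

*Proof.* Suppose that the inequality fails. Choose $\varepsilon$ with
$$e^{-h(Z)}<\varepsilon<\tau(Z)/\sqrt{N+1}.$$
By (H1) there is a nonzero $\varepsilon$-small section $\sigma$ on $\mathcal Z$.

After enlarging $F$, it suffices to treat a finite étale cover $\mathcal Z'\to\mathcal Z$ such that the components of $Z'$ are geometrically connected. Let $Z_1$ be one of these components. We must show that $Z_1\to Z$ has degree one.

Let $\mathcal T$ be the closure of $Z_1\times_FZ_1$ in $\mathcal Z'\times_{\mathcal O_F}\mathcal Z'$. Let $f$ and $g$ be its two maps to $\mathbb P^N$. Then $T$ is integral and its image has dimension $2m=N$. The scheme $\mathcal Y$ is contained in $\mathcal Z'\times_{\mathcal Z}\mathcal Z'$, in which the diagonal is open and closed. Let $\phi$ be the characteristic function of the diagonal.

Over the subset $\{\operatorname{dist}<\varepsilon\sqrt{N+1}\}$ of $(Z\times_FZ)(\mathbb C)$, the homotopy of 3.3 gives an isomorphism between the two pullbacks of the cover $Z'(\mathbb C)$. This isomorphism is the identity over the diagonal. The characteristic function of its graph is locally constant, and extends $\phi$ to $\Omega_\varepsilon$.

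By Theorem 3.2, $\phi$ is constant on the part of $Z_1\times_ZZ_1$ where $\sigma\ne0$. Every component of $Z_1\times_ZZ_1$ maps onto $Z$, and therefore meets this part. So $Z_1\times_ZZ_1$ is equal to the diagonal. □

**COROLLARY 3.5.** — *Fix an integer $\delta$, and a compact set $C$ of complex points of the Hilbert scheme of smooth connected $m$-folds in $\mathbb P^{2m}$. Consider the subvarieties defined over a number field of degree at most $\delta$ whose conjugates all lie in $C$. For all but finitely many of them, $\mathcal Z$ is geometrically simply connected.*

*Proof.* On $C$ the degree is bounded and $\tau$ is bounded below. By Theorem 3.4 the exceptions have bounded height. They are finite in number by Northcott's theorem for cycles ([16], §3.2). □

## 4. The Barth–Larsen theorem

Let $Z_1,Z_2\subset\mathbb P^N_F$ be as in 3.3, of dimensions $m_1$ and $m_2$. Their *join* is the closed subscheme $\mathcal J\subset\mathbb P^{2N+1}_{\mathcal O_F}$, with coordinates $(x:y)$, cut out by the equations of $\mathcal Z_1$ in $x$ and those of $\mathcal Z_2$ in $y$.

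Let $j:\mathcal J^\circ\hookrightarrow\mathcal J$ be the open set where $x\ne0$ and $y\ne0$. It is a $\mathbb G_m$-torsor over $\mathcal Z_1\times_{\mathcal O_F}\mathcal Z_2$. The closed subscheme $\mathcal Y=\{x=y\}$ of $\mathcal J$ is contained in $\mathcal J^\circ$, and is isomorphic to $\mathcal Z_1\cap\mathcal Z_2$. Put
$$\widetilde\Omega_\varepsilon=\{(x:y)\in J^\circ(\mathbb C)\ :\ \operatorname{dist}(x,y)<\varepsilon\sqrt{N+1}\}.$$

In the form given in [11], the connectedness theorem implies that the pair $(J^\circ(\mathbb C),Y(\mathbb C))$ has no cohomology in degrees $\le m_1+m_2-N$. We treat the next degree.

**THEOREM 4.1.** — *Put $i=m_1+m_2-N+1$, and assume that*
$$\max\big(e^{-\mu(Z_1)},e^{-\mu(Z_2)}\big)<\varepsilon\le\frac1{\sqrt{N+1}}.$$
*If a class in $H^i(\mathcal J^\circ,\mathcal Y;\Lambda)$ vanishes in $H^i(\widetilde\Omega_\varepsilon,Y(\mathbb C);\Lambda)$, then it vanishes in $H^i(J^\circ(\mathbb C),Y(\mathbb C);\Lambda)$.*

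*Proof.* We apply Theorem 2.2 on $\mathcal J$ to
$$K=Rj_*\Lambda[m_1+m_2+1],\qquad \mathcal E=\mathcal O(d)^{\oplus(N+1)},\qquad s=\sum_{a=0}^N(x_a-y_a)^de_a .$$
The bundle $\mathcal E$ is ample, and the zero locus of $s$ is $\mathcal Y$ as a set. The variety $J^\circ$ is smooth of dimension $m_1+m_2+1$, and $Rj_*$ is left $t$-exact. So $K|_J$ lies in ${}^pD^{\ge0}$. Since $c=N+1$, we have
$$H^{1-c}(\mathcal J,\mathcal Y;K)=H^i(\mathcal J^\circ,\mathcal Y;\Lambda),$$
and likewise on the complex points. It remains to find, for some $d$, a family that is small for $\widetilde\Omega_\varepsilon$ and whose span contains $s$.

Choose $\varepsilon'<\varepsilon$ that still exceeds both numbers $e^{-\mu(Z_1)}$ and $e^{-\mu(Z_2)}$. By (H2), for some large $k$ there are finitely many $\varepsilon'$-small sections $\sigma_\nu$ spanning $H^0(Z_1,\mathcal O(k))$ over $\mathbb Q$. There are likewise sections $\sigma'_\nu$ for $Z_2$, with the same $k$. As $k$ is large, they are all given by forms with coefficients in $\mathcal O_F$.

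In multi-index notation, take as our family the sections
$$x_a^{\,u}\,y_a^{\,v}\,\sigma(x)^\alpha\,\sigma'(y)^\beta\,e_a,\qquad 0\le u,v<k,\quad u+v+k|\alpha|+k|\beta|=d .$$
On $J$, the monomial $x_a^k$ is a rational combination of the $\sigma_\nu(x)$, and $y_a^k$ is a rational combination of the $\sigma'_\nu(y)$. So the span of the family contains every monomial of $(x_a-y_a)^de_a$, and hence contains $s$.

The number $r_d$ of these sections grows polynomially with $d$. At a point $(x,y)$ with $R=\max(\|x\|,\|y\|)$, each of them has absolute value at most $\varepsilon'^{\,d-2k}R^d$. Choose $d$ with $r_d\,\varepsilon'^{\,d-2k}<\varepsilon^d$. At a zero of $s_\lambda$ with $\max|\lambda_j|\le1$, we then have
$$\|x-y\|<\varepsilon\sqrt{N+1}\,R\le R .$$
This forces $x\ne0$ and $y\neq0$. As in $(*)$, the point lies in $\widetilde\Omega_\varepsilon$. □

For a smooth $m$-fold in $\mathbb P^N(\mathbb C)$, the theorem of Barth and Larsen says that restriction from $\mathbb P^N(\mathbb C)$ is bijective on cohomology in degrees $\le2m-N$. Classes that live on the integral model obey it for one more degree.

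**THEOREM 4.2.** — *Let $Z$ be as in 3.3, with $i=2m-N+1\ge1$. Assume that*
$$\mu(Z)>\log\frac{\sqrt{N+1}}{\tau(Z)}.$$
*Then, for every finite field $\Lambda$ and every embedding $v:F\to\mathbb C$, the image of*
$$H^i(\mathcal Z,\Lambda)\longrightarrow H^i(Z_v(\mathbb C),\Lambda)$$
*is contained in the image of $H^i(\mathbb P^N(\mathbb C),\Lambda)$.*

*Proof.* Take $Z_1=Z_2=Z$, and choose $\varepsilon$ with $e^{-\mu(Z)}<\varepsilon<\tau(Z)/\sqrt{N+1}$. Let $p_1,p_2:\mathcal J^\circ\to\mathcal Z$ be the two projections.

The map $p_1$ retracts $\mathcal J^\circ$ onto $\mathcal Y\cong\mathcal Z$. So cohomology relative to $\mathcal Y$ is the kernel of restriction to $\mathcal Y$. The same is true for $J^\circ(\mathbb C)$ and for $\widetilde\Omega_\varepsilon$.

Let $\gamma\in H^i(\mathcal Z,\Lambda)$. The class $p_1^*\gamma-p_2^*\gamma$ vanishes on $\mathcal Y$, so it belongs to $H^i(\mathcal J^\circ,\mathcal Y;\Lambda)$. It vanishes on $\widetilde\Omega_\varepsilon$, where $p_1$ and $p_2$ are homotopic. By Theorem 4.1, it vanishes on $J^\circ(\mathbb C)$.

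Restrict this identity to the fibre of $p_2$ above a point of $Z_v(\mathbb C)$. That fibre is the punctured affine cone over $Z_v(\mathbb C)$, and $p_2^*\gamma$ is zero on it because $i\ge1$. Hence the pullback of $\gamma$ to the punctured cone is zero.

By the Gysin sequence, the image of $\gamma$ in $H^i(Z_v(\mathbb C),\Lambda)$ is the product of the hyperplane class with a class of degree $i-2$. This last class comes from $\mathbb P^N(\mathbb C)$ by the theorem of Barth and Larsen. □

## 5. Complements

For the zero locus of a vector bundle, the hypothesis at infinity can be read on the space of sections. We return to the notation of 2.1.

**PROPOSITION 5.1.** — *Let $X$ be smooth of pure dimension $n\geq c$. Let $\mathcal E$ be ample on $X$, and let $s\in\sum\mathbb Zt_j$. Assume that $s_\lambda$ is transverse to the zero section on $X(\mathbb C)$ whenever $\max|\lambda_j|\le1$.*

*Then, for every finite field $\Lambda$, the image of $H^{n-c}(\mathcal Y,\Lambda)$ in $H^{n-c}(Y(\mathbb C),\Lambda)$ is contained in the image of $H^{n-c}(X(\mathbb C),\Lambda)$.*

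*If the $t_j$ generate $\mathcal E$ on $X$, the transversality hypothesis holds for $s=\sum n_jt_j$ for a set of $(n_j)\in\mathbb Z^r$ of density one.*

*Proof.* Take $K=\Lambda[n]$. Transversality persists on some large polydisc. By Ehresmann's theorem the sheaf $\mathcal G$ of 2.3 is constant on that polydisc. Apply Lemma 2.5 to the coboundary of a class in $H^{n-c}(\mathcal Y,\Lambda)$. This proves the first assertion.

If the $t_j$ generate $\mathcal E$, then by Bertini's theorem the non-transverse sections lie in the zero set of a nonzero polynomial $P$, of degree $\delta$ say. If the hypothesis fails at a lattice point of size at most $H$, then $P$ is $O(H^{\delta-1})$ at that point. There are $o(H^r)$ such points. □

Fulton and Hansen deduce from their theorem that an unramified map from a complete irreducible $m$-fold to $\mathbb P^N$ is an embedding when $N<2m$. The same deduction now reaches $N=2m$.

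**PROPOSITION 5.2.** — *Let $f:\mathcal X\to\mathbb P^{2m}_{\mathcal O_F}$ be finite and unramified, with $X$ geometrically integral of dimension $m$ over $F$. Assume that the $\varepsilon$-small sections have no common zero on $X$. Assume also that no connected component of $\Omega_\varepsilon\subset(X\times_FX)(\mathbb C)$ contains both a point of the diagonal and a pair $x\ne x'$ with $f(x)=f(x')$. Then $f$ is a closed immersion on $X$.*

*Proof.* Apply Theorem 3.2 to $\mathcal T=\mathcal X\times_{\mathcal O_F}\mathcal X$, with $\phi$ the characteristic function of the diagonal in $\mathcal Y$. This function is locally constant because $f$ is separated and unramified. It extends to $\Omega_\varepsilon$ by the last hypothesis. Since $B_\varepsilon$ is empty, $Y$ is the diagonal. So $f|_X$ is a proper monomorphism. □

**5.3.** The closed unit polydisc in 2.1 and 5.1 cannot be replaced by the open one. Take $\mathcal X=\mathbb P^1_{\mathbb Z}$, $\mathcal E=\mathcal O(2)$ and $s=t_1=x_0x_1$. For $|\lambda|<1$ the zeros of $s_\lambda$ are $0$ and $\infty$. Yet $\mathcal Y$ is disconnected.

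**5.4.** Some hypothesis at infinity is needed in 3.4 and 4.2. Let $b$ be a root of $b^2-64b+1$, so that $b$ is a unit. The smooth plane cubic
$$y^2+xy=x^3+bx$$
has unit discriminant $b^2(1-64b)=-b^4$. Its point $(0,0)$ has order $2$ and is disjoint from the zero section. The quotient by this point is an elliptic scheme with a geometrically connected étale double cover. Over the integers of a finite extension, this quotient is again a smooth plane cubic.

**5.5.** The results fall short of a complete arithmetic analogue in two ways. First, they describe the image of the cohomology of an integral model in that of its complex points. They do not bound the classes that vanish on the geometric generic fibre, which would require hypotheses on the special fibres. Second, Theorem 4.2 is stated with the minimal height $\mu(Z)$. In degree one, Theorem 3.4 allows the height $h(Z)$ to be used instead. I do not know whether $h(Z)$ suffices in higher degrees.

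## Bibliography

[1] W. Barth – Transplanting cohomology classes in complex-projective space, *Amer. J. Math.* 92 (1970), 951–967.

[2] M. E. Larsen – On the topology of complex projective manifolds, *Invent. Math.* 19 (1973), 251–260.

[3] W. Fulton, J. Hansen – A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings, *Ann. of Math.* 110 (1979), 159–166.

[4] A. J. Sommese – Submanifolds of abelian varieties, *Math. Ann.* 233 (1978), 229–256.

[5] Y. Ihara – Horizontal divisors on arithmetic surfaces associated with Belyi uniformizations, in *The Grothendieck Theory of Dessins d'Enfants*, London Math. Soc. Lecture Note Ser. 200 (1994), 245–254.

[6] J.-B. Bost – Potential theory and Lefschetz theorems for arithmetic surfaces, *Ann. Sci. École Norm. Sup.* 32 (1999), 241–312.

[7] J.-B. Bost, F. Charles – Quasi-projective and formal-analytic arithmetic surfaces, arXiv:2206.14242.

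[8] J.-L. Brylinski – Transformations canoniques, dualité projective, théorie de Lefschetz, transformations de Fourier et sommes trigonométriques, *Astérisque* 140–141 (1986), 3–134.

[9] G. Laumon – Transformation de Fourier homogène, *Bull. Soc. Math. France* 131 (2003), 527–551.

[10] D. Harbater – Galois covers of an arithmetic surface, *Amer. J. Math.* 110 (1988), 849–885.

[11] W. Fulton, R. Lazarsfeld – Connectivity and its applications in algebraic geometry, in *Algebraic Geometry (Chicago, 1980)*, Lecture Notes in Math. 862 (1981), 26–92.

[12] S. I. Arkhipov, M. V. Bondarko – Some étale Lefschetz and Barth-type theorems in arbitrary characteristic, arXiv:2507.06816.

[13] M. Artin, A. Grothendieck, J.-L. Verdier – *Théorie des topos et cohomologie étale des schémas* (SGA 4), tome 3, Lecture Notes in Math. 305 (1973), Exposés XII, XIV, XVI and XVII.

[14] O. Gabber – Affine analog of the proper base change theorem, *Israel J. Math.* 87 (1994), 325–335.

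[15] A. Beilinson, J. Bernstein, P. Deligne – Faisceaux pervers, *Astérisque* 100 (1982).

[16] J.-B. Bost, H. Gillet, C. Soulé – Heights of projective varieties and positive Green forms, *J. Amer. Math. Soc.* 7 (1994), 903–1027.

[17] S. Zhang – Positive line bundles on arithmetic varieties, *J. Amer. Math. Soc.* 8 (1995), 187–221.
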